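\documentclass{amsart}
\usepackage{amsfonts, amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\G}{\Gamma(M)}
\newcommand{\Gd}{\Gamma(M)^{\diamond}}
\newcommand{\lw}{\leq_{\omega}}
\newcommand{\ew}{\equiv_{\omega}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Orbit equivalence rigidity for normal subgroups]{Orbit equivalence rigidity for normal subgroups \\ of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a normal subgroup of the mapping class group of a closed orientable surface of genus at least $3$. Suppose that some non-trivial element of $N$ is the identity on a connected subsurface carrying more than half of the Euler characteristic. We prove that all free ergodic probability-measure-preserving actions of $N$, and of finite direct products of such groups, are orbit equivalence superrigid. The bound of one half is optimal in every genus. A conjecture of Brendle and Margalit on commensurators of normal subgroups follows.
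\end{abstract}

\maketitle

\section{Introduction}\label{sec-int}

Kida \cite{kida-oe} proved that an ergodic standard action of a mapping class group can essentially be recovered from its orbits. This paper extends his theorem to normal subgroups of infinite index, under an optimal bound on the support of a single element. Discrete groups are countable here, and an action is called {\it standard} if it is an essentially free action on a standard Borel space preserving a finite positive measure.

\begin{defn}
Two ergodic standard actions are {\it weakly orbit equivalent (WOE)} if their orbit equivalence relations have isomorphic restrictions to sets of positive measure. They are {\it virtually conjugate} if, after each is divided by a finite normal subgroup, they are induced from conjugate actions of finite index subgroups. An ergodic standard action is {\it OE superrigid} if it is virtually conjugate to every ergodic standard action, of any discrete group, to which it is WOE.
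\end{defn}

Surfaces are compact, connected and orientable. For a surface $M$ of genus $g$ with $p$ boundary components we put $\kappa(M)=3g+p-4$. We denote its mapping class group by $\G$, its extended mapping class group by $\Gd$, and its curve complex by $C(M)$.

The first OE superrigid actions were found by Furman \cite{furman2} among actions of higher rank lattices, and Monod and Shalom \cite{ms} obtained rigidity theorems for direct products. The main theorem of \cite{kida-oe}, which rests on \cite{kida} and \cite{kida-mer}, gives OE superrigidity for all ergodic standard actions of finite index subgroups of $\Gamma(M_1)^{\diamond}\times \cdots \times \Gamma(M_n)^{\diamond}$ when $\kappa(M_i)>0$. Chifan and Kida \cite{ck} extended it to particular normal subgroups of infinite index, namely surface braid groups, the Torelli group and the Johnson kernel. More recently, Chifan \cite{chifan} passed from orbit equivalence to von Neumann algebras, and Gurieva \cite{gur} studied measurable self-embeddings of $\G$.

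Some hypothesis on a normal subgroup is needed, since it may be free \cite{dgo} or a right-angled Artin group \cite{cmm}. On the algebraic side, Brendle and Margalit \cite{bm} computed the commensurator of every normal subgroup containing an element supported on less than a third of the genus, and conjectured that a third can be replaced by a half. We work with the following condition.

\begin{defn}
Let $M$ be a closed surface of genus $g\geq 3$. A non-trivial element of $\G$ is {\it small} if it has a representative which is the identity on a connected subsurface $C$ with essential boundary and with
\[-\chi(C)>g-1=-\chi(M)/2.\]
\end{defn}

\begin{thm}\label{thm-main}
For each $i\in \{1,\ldots,n\}$, let $N_i$ be either
\begin{enumerate}
\item[(a)] a normal subgroup of $\Gamma(M_i)$ containing a small element, where $M_i$ is closed and of genus at least $3$; or
\item[(b)] the group $\Gamma(M_i)$, where $M_i$ is any surface with $\kappa(M_i)>0$.
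\end{enumerate}
Let $\Gamma$ be a discrete group abstractly commensurable with $N_1\times \cdots \times N_n$. Then every ergodic standard action of $\Gamma$ is OE superrigid. Moreover, every discrete group measure equivalent to $\Gamma$ is isomorphic to $\Gamma$ up to finite kernels and finite index.
\end{thm}

When all the factors are of type (b), this is due to Kida. The strict inequality in the definition of a small element cannot be relaxed:

\begin{thm}\label{thm-sharp}
For every closed surface $M$ of genus $g\geq 3$, there is a non-trivial element of $\G$ which is the identity on a connected subsurface $C$ with $-\chi(C)=g-1$, and whose normal closure has an ergodic standard action that is not OE superrigid.
\end{thm}

In the next three corollaries, $M$ is closed and of genus $g\geq 3$.

\begin{cor}\label{cor-ex}
All ergodic standard actions of the following groups are OE superrigid:
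\begin{enumerate}
\item[(i)] if $g\geq 4$, every term of the Johnson filtration, and of the lower central series and the derived series of the Torelli group;
\item[(ii)] every normal subgroup of $\G$ containing a non-zero power of the Dehn twist about a curve which does not bound a subsurface of genus $g/2$.
\end{enumerate}
\end{cor}

The exception in (ii) is necessary, because high powers of the excluded twist have free normal closure \cite{cmm}.

Brendle and Margalit attach an integer $\hat{g}(N)$ to a normal subgroup $N$. All we need to know is that $N$ contains a non-trivial element supported in a subsurface of genus $\hat{g}(N)$ with connected boundary. They prove the second assertion below for $g\geq 3\hat{g}(N)+1$, and conjecture it for $g\geq 2\hat{g}(N)+1$ in \cite[Section 1.1]{bm}.

\begin{cor}\label{cor-comm}
If $N$ is normal in $\Gd$ and contains a small element, then the natural maps $\Gd \to \Aut(N)\to {\rm Comm}(N)$ are isomorphisms. In particular, this holds if $g\geq 2\hat{g}(N)+1$.
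\end{cor}

Our last corollary also uses the preprint \cite{chifan}.

\begin{cor}\label{cor-vn}
Let $N$ be a normal subgroup of $\G$ containing a small element. If an ergodic standard action of $N$ and an ergodic standard action of a discrete group have isomorphic crossed product von Neumann algebras, then they are virtually conjugate.
\end{cor}

\begin{rem}
We do not assert that rigidity fails for every normal subgroup without small elements. We also do not treat normal subgroups of infinite index when $M$ has boundary.
\end{rem}

The overall scheme of the proof is that of Furman and Kida. However, $N$ may contain no power of a Dehn twist, so we cannot detect curves through twists. In Section \ref{sec-me} we detect instead the ways of cutting $M$ into two connected pieces of almost equal size. These form a poset, closely related to the complexes of dividing sets in \cite{bm}. The main new step, taken in Section \ref{sec-poset}, is to extract a mapping class from an automorphism of this poset, although the poset has only three levels. The results above are deduced in Section \ref{sec-oe}.

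\section{Automorphisms of the poset of sides}\label{sec-poset}

In this section $M$ is closed and of genus $g\geq 3$. Subsurfaces have essential boundary. Curves and subsurfaces are taken up to isotopy. We write $|V|=-\chi(V)$, and $T_d$ for the twist about a curve $d$. A {\it domain} is a connected subsurface other than a pair of pants. For a domain $Y$, let $\pi_Y$ and $d_Y$ be the subsurface projection and the projection distance of \cite{mm}. We use the following known results.

\begin{thm}\label{thm-known}
\begin{enumerate}
\item[(i)] {\rm (\cite{rs})} Every quasi-isometry of $C(M)$ is at bounded distance from a unique element of $\Gd$.
\item[(ii)] {\rm (\cite{bkmm})} Every quasi-isometry of $\Gd$ is at bounded distance from left multiplication by a unique element of $\Gd$.
\item[(iii)] {\rm (\cite{wat}, after \cite{cr})} For each $K$ there is $K'$ such that two curves $a$, $b$ satisfy $i(a,b)\leq K'$ if $d_Y(a,b)\leq K$ for all domains $Y$ to which both project.
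\end{enumerate}
\end{thm}

\begin{defn}
A {\it side} is a subsurface $V$ such that $V$ and the closure $V^c$ of its complement are connected and have negative Euler characteristic. It is {\it low}, {\it balanced} or {\it high} if $|V|$ is $g-2$, $g-1$ or $g$, respectively.
\end{defn}

The boundary of a side is a minimal separating multicurve, and no two of its components are isotopic. A low side of genus $h$ has $g-2h$ boundary components, and its complement has genus $h+1$. A balanced side of genus $h$ has $g+1-2h$ boundary components, and its complement has genus $h$.

For a non-separating proper arc $\beta$ in $V^c$, let $V+\beta$ be a regular neighborhood of $V\cup \beta$. For a non-separating arc $\alpha$ in $V$, put $V-\alpha=(V^c+\alpha)^c$. The {\it foot} of such an arc is the set of components of $\partial V$ which it meets. A non-separating arc is a {\it loop at $c$} if its foot is $\{c\}$, and a {\it bridge} if its foot has two elements.

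\begin{lem}\label{lem-side}
\begin{enumerate}
\item[(i)] A connected subsurface $C$ which contains a side $V$ and satisfies $|C|=|V|$ is equal to $V$.
\item[(ii)] If $V\subsetneq V'$ are sides, then $V+\beta \subset V'$ for some non-separating arc $\beta$ in $V^c$. Thus $V'$ covers $V$ in the poset of sides if and only if $V'=V+\beta$.
\item[(iii)] At most one side covers two given distinct sides.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), $C\setminus V$ consists of annuli. They are collars because $\partial V$ has no parallel components.

In (ii), let $B$ be a non-annular component of $V'\setminus V$. It meets both $\partial V$ and $\partial V'$. If it meets two components of $\partial V$, join them by an arc in $B$. If it has positive genus, take a loop in $B$. Otherwise take an arc in $B$ separating two components of $\partial V'$. This arc does not separate $V^c$ because $V'^c$ is connected.

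In (iii), suppose that $V'$ covers $V_1\neq V_2$, and let $F\subset V'$ be the subsurface which they fill. Then $|F|>|V_1|$, so $|F|=|V'|$. As $\partial V'$ has no parallel components, $V'$ is the union of $F$ and all annular components of its complement.
\end{proof}

Let $H$ be a non-empty set of integers $h$ with $0\leq h<g/2$. Let $P=P_H$ consist of the low sides with genus in $H$, their complements, and the balanced sides with genus in $H\cup (H+1)$. The latter are exactly the balanced sides containing a low member of $P$. If $V'$ covers $V$ in $P$, we call $V'$ an {\it upper neighbor} of $V$, and $V$ a {\it lower neighbor} of $V'$. For $R\subset Q$ in $P$ with $R$ low and $Q$ high, the {\it interval} $(R,Q)$ is the set of balanced sides between them. Let $\Aut(P)$ be the group of poset automorphisms commuting with $V\mapsto V^c$. The goal of this section is the following

\begin{thm}\label{thm-poset}
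There is a Borel homomorphism $r\colon \Aut(P)\to \Gd$ which is left inverse to the natural homomorphism $\Gd \to \Aut(P)$.
\end{thm}

We shall use a simple observation. Let $W$ be balanced, $R=W-\alpha$ and $Q=W+\beta$. If the feet of $\alpha$ and $\beta$ are disjoint, then $Q\setminus R$ consists of two pairs of pants and some collars, and $(R,Q)=\{W, R+\beta\}$. If the feet meet, then $Q\setminus R$ has a component $B$ with $|B|=2$ in which a component of $\partial W$ is non-peripheral, and twisting in $B$ shows that $(R,Q)$ is infinite. Hence automorphisms of $P$ preserve the relation that the feet of a lower and an upper neighbor meet.

\subsection{Low sides with at least three boundary components}

\begin{proof}[Proof of Theorem \ref{thm-poset} when $b=g-2h\geq 3$ for some $h\in H$]
Fix such an $h$ and let $\phi \in \Aut(P)$.

Let $W\in P$ be balanced, with $n$ boundary components. The feet of its upper neighbors are all singletons, or all pairs, or all singletons and all pairs. Its lower neighbors have the same family of feet. For an upper neighbor $Q$, let $A(Q)$ be the set of lower neighbors whose foot meets that of $Q$, and consider the sets $A(Q)$ which are minimal under inclusion.

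If loops occur, the minimal sets come exactly from the loops, and they correspond bijectively to the components of $\partial W$. A lower neighbor then lies in exactly one minimal set if and only if it is given by a loop. If only bridges occur, then either $n\leq 3$ and there is only one minimal set, or $n\geq 4$ and every lower neighbor lies in several of them.

Now let $W$ have genus $h+1$, so that loops occur and $n=b-1\geq 2$. By the above, loops occur at $\phi W$, and there is a bijection $\phi_W$ from the components of $\partial W$ to those of $\partial \phi W$ such that $\phi$ takes neighbors given by loops at $c$ to neighbors given by loops at $\phi_W(c)$. In particular, $\phi$ preserves the balanced sides of genus $h+1$ and the low sides of genus $h$, and $\phi_{W^c}=\phi_W$. We show in two steps that $\phi_W(c)$ depends only on $c$.

First fix a low side $R$ of genus $h$ with $c\subset \partial R$. Let $W=R+\beta$, where $\beta$ is a bridge missing $c$. Since $R^c$ has positive genus, there is a loop $\delta$ at $c$ in $R^c$ disjoint from $\beta$. The interval $(R,W+\delta)$ is $\{W,R+\delta\}$. Applying $\phi$, we find that $\phi(R+\delta)$ is obtained from $\phi R$ by adding a loop at $\phi_W(c)$. So $\phi_W(c)$ is a component of $\partial \phi R$ determined by $\delta$. Two disjoint loops at $c$ with non-separating union are disjoint from a common bridge missing $c$. By \cite[Theorem 1.4]{harer}, any two loops at $c$ are joined by a sequence of loops in which consecutive terms are disjoint and have non-separating union. Thus $\phi_W(c)$ does not depend on $\beta$. Call it $\phi_R(c)$.

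Next we vary $R$, using Putman's connectivity argument \cite{put}. Cut $M$ along $c$, and write the result $F$ as a row of two-holed tori $E_1,\ldots,E_{g-1}$. In $E_l$ choose disjoint non-separating curves $x_l$, $x_l'$ which together separate the two components of $\partial E_l$, and a curve $y_l$ crossing each of them once. In the four-holed sphere bounded by $x_l$, $x_l'$, $x_{l+1}$, $x_{l+1}'$, choose a curve $z_l$ which separates $x_l\cup x_{l+1}$ from $x_l'\cup x_{l+1}'$ and crosses each of $y_l$, $y_{l+1}$ once. The twists about these curves generate the pure mapping class group of $F$ (see \cite{lp}).

With $k=h+b-2$, the curves
\[c,\ x_{h+1},\ z_{h+1},\ \ldots,\ z_{k-1},\ x_k'\]
bound a low side $R$ of genus $h$. Each generator $T$ either fixes $R$, or is the twist about some $y_l$ crossing two components of $\partial R\setminus c$ once each. In the latter case $R$ and $TR$ are both covered by $R+(y_l\cap R^c)$, so $\phi_{TR}(c)=\phi_R(c)$. The same holds for all translates of these pairs by the pure mapping class group of $F$. This group is transitive on the low sides of genus $h$ which have $c$ in their boundary and lie on a given side of $c$. Every balanced $W$ of genus $h+1$ with $c\subset \partial W$ covers a low side of genus $h$ with $c$ in its boundary, and $\phi_{W^c}=\phi_W$. Therefore $\phi_*(c)=\phi_W(c)$ is well defined.

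The map $\phi \mapsto \phi_*$ is an action of $\Aut(P)$ on the non-separating curves which extends that of $\Gd$. Join two such curves by an edge if they are disjoint and their union is non-separating. As $b\geq 3$, this happens exactly when they are distinct boundary components of a low side of genus $h$. So $\phi_*$ is an automorphism of the resulting graph.

The inclusion of this graph in $C(M)$ is a quasi-isometry. Indeed, two non-separating curves are at distance at most $2$ if they are disjoint, or if they are both disjoint from a separating curve, and any two disjoint separating curves miss a common non-separating curve. Theorem \ref{thm-known} (i) now defines $r$. Its fibers are given by a bounded distance condition, so it is Borel.
\end{proof}

\subsection{The remaining case}

From now on $H=\{h\}$ with $h=\lfloor (g-1)/2\rfloor \geq 1$. If $g$ is odd, low sides have one boundary component and balanced members of $P$ have two. If $g$ is even, low sides have two, and balanced members of $P$ have three or one, according as their genus is $h$ or $h+1$. The feet of a lower and an upper neighbor now always meet, so the previous argument gives nothing. We shall instead bound the subsurface projections of the image of a finite subset of $P$, uniformly over $\Aut(P)$.

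For an interval $(R,Q)$, the non-annular component of $Q\setminus R$ is either a two-holed torus or a four-holed sphere. In the first case we call the interval {\it toral}. The second case occurs only for even $g$, and then the sphere has two boundary components on $\partial R$ and two on $\partial Q$. A balanced member of $P$ lies in a toral interval if and only if it has genus $h$.

Put $m=g+1$, and present $M$ as the double cover of the sphere branched at points $p_j$, $j\in \Z/2m$, placed in this order on a circle. Let $c_j$ be the preimage of the arc $[p_j,p_{j+1}]$. Let $V(i,j)$ be the preimage of a disk neighborhood of the arc $[p_{i+1},p_j]$. Put
\[v_{2i}=V(i,i+m),\qquad v_{2i+1}=V(i+1,i+m).\]
Then $(v_a)_{a\in \Z/4m}$ is a cycle of neighbors in $P$, alternately balanced and low, and $v_{2i+2m}=v_{2i}^c$. Of two consecutive terms, one has connected boundary.

\begin{defn}
Let $\mathcal{L}$ be a set and $\ell \colon P\to \{0,1,2\}\sqcup \mathcal{L}$ a map. Call $V$ {\it cut} if $\ell(V)\in \mathcal{L}$, and {\it uncut} otherwise. We say that $\ell$ is a {\it labeling} if the following hold.
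\begin{enumerate}
\item[(L1)] $\ell(V^c)=\ell(V)$ if $V$ is cut, and $\ell(V^c)=2-\ell(V)$ otherwise.
\item[(L2)] Let $V'$ cover $V$. If both are cut, then $\ell(V)=\ell(V')$. If both are uncut, then $\ell(V')-\ell(V)\in \{0,1\}$. If only $V$ is uncut, then $\ell(V)=0$. If only $V'$ is uncut, then $\ell(V')=2$.
\item[(L3)] A cut side has at most one uncut lower neighbor and at most one uncut upper neighbor.
\item[(L4)] If $W$ lies in a toral interval $(R,Q)$, $\ell(R)=0$ and $\ell(W)=1$, then $\ell(Q)=2$.
\item[(L5)] For every $\gamma \in \G$, some $\gamma v_a$ is cut.
\end{enumerate}
\end{defn}

In the application, the numbers record whether a domain lies outside a side, on its boundary or inside it, and the elements of $\mathcal{L}$ record projections to the domain up to bounded error. Note that $\ell \circ \gamma$ is a labeling whenever $\ell$ is a labeling and $\gamma \in \G$. Below, ``almost all'' means all but finitely many.

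\begin{lem}\label{lem-line}
Let $\ell$ be a labeling, and let $V\in P$ be a cut side, low or balanced. Let $d$ be a curve meeting $\partial V$ transversely in two points. Assume that $\beta=d\cap V^c$ is non-separating in $V^c$. If $V$ is balanced, assume also that $\alpha=d\cap V$ is non-separating in $V$. Then $\ell(T_d^nV)=\ell(V)$ for almost all $n\in \Z$.
\end{lem}

\begin{proof}
Write $T=T_d$.

{\it Case 1: $V$ is balanced of genus $h$, and $\alpha$, $\beta$ are bridges.} The sides $R=V-\alpha$ and $Q=V+\beta$ are fixed by $T$, and the sides $W_n=T^nV$ are distinct members of the toral interval $(R,Q)$. If $R$ or $Q$ is cut, we conclude by (L2) and (L3). Otherwise $\ell(R)=0$ and $\ell(Q)=2$, so each $W_n$ is cut or has value $1$.

Write $W_n=R+a_n$, where $a_0$ is a loop at a component $u$ of $\partial R$ which crosses $d$ once, and $a_n=T^na_0$. The torus in $Q\setminus R$ is a regular neighborhood of $u\cup a_0\cup d$ in $R^c$. Recall that $Q^c$ has genus $h\geq 1$.

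Suppose first that $\ell(W_k)=1$ for some $k$. Cutting $R^c$ along $a_0\cup d$ gives a copy of $Q^c$. Choose in it a non-separating arc $z$ joining the two segments of $u\setminus a_0$. Then $z$ is a loop at $u$ which is disjoint from every $a_n$ and whose ends link those of $a_n$. Put $Z=R+z$ and $Q_n=R+a_n+z$. The interval $(R,Q_n)$ is toral and contains $W_n$ and $Z$. The sides $Q_n$ are distinct from one another and from $Q$, because $a_0$, $d$, $z$ are homologically independent in $R^c/u$.

Since $Q$ is an uncut upper neighbor of $W_0$, the side $Q_0$ is cut by (L3). By (L4), $\ell(Q_k)=2$. If $Z$ were uncut, (L2) would give $\ell(Z)=0$ from $Q_0$ and $\ell(Z)\neq 0$ from $Q_k$. So $Z$ is cut, and by (L3) so is $Q_n$ for every $n\neq k$. For such $n$, the side $W_n$ cannot have value $1$. Hence it is cut, and $\ell(W_n)=\ell(Q_n)=\ell(Z)$. This includes $n=0$, as required.

Suppose next that all $W_n$ are cut. It is enough to prove $\ell(W_0)=\ell(W_1)$, since the same argument applies to each $\ell \circ T^n$. Realize $a_0$ and $a_1$ as disjoint loops with linked ends. Cutting $R^c$ along them gives a copy of $Q^c$. A non-separating arc there which joins the two copies of $a_0$ closes up to a curve $d'$. This curve crosses $a_0$ once, misses $a_1$, and crosses $\partial Q$ essentially.

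The side $Q'=W_0+(d'\cap W_0^c)$ is an upper neighbor of $W_0$ different from $Q$, so it is cut. The twist $T_{d'}$ fixes $Q'$ and $W_1$. Thus the sides $T_{d'}^jW_0$ are distinct lower neighbors of $Q'$, and the sides $T_{d'}^jQ$ are distinct upper neighbors of $W_1$. For some $j$ both are cut, and then
\[\ell(W_0)=\ell(Q')=\ell(T_{d'}^jW_0)=\ell(T_{d'}^jQ)=\ell(W_1).\]

{\it Case 2: $V$ is low.} We may assume that $T$ does not fix $V$. The sides $T^nV$ are then distinct lower neighbors of $U=V+\beta$. If $U$ is cut, we are done. Otherwise $\ell(U)=2$, so no $T^nV$ has value $0$.

Choose a loop $\delta$ in $V^c$ disjoint from $\beta$. If $\beta$ is a loop, require the ends of $\delta$ to link those of $\beta$. There are infinitely many choices of $V+\delta$, so by (L3) we may assume that it is cut. It has genus $h$, and $d$ crosses two distinct components of its boundary. By Case 1, $\ell(T^n(V+\delta))=\ell(V+\delta)=\ell(V)$ for almost all $n$. For these $n$, the lower neighbor $T^nV$ does not have value $0$, so it is cut and has the same value.

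{\it Case 3: $V$ is balanced, and $\alpha$, $\beta$ are loops.} Cutting $V$ along $\alpha$ creates two new boundary components $u$, $u'$. Take an arc $\delta$ in $V$ disjoint from $\alpha$ which starts on $u$. Let it end on $u'$ if $V$ has genus $h+1$, and on a component of $\partial V$ missed by $\alpha$ if $V$ has genus $h$. Then $R=V-\delta$ belongs to $P$. Twisting about $u$ gives infinitely many such $R$, so we may assume that $R$ is cut. The arc $\beta$ is non-separating in $R^c$, and Case 2 gives $\ell(T^nR)=\ell(V)$ for almost all $n$.

The same argument for $V^c$ gives an upper neighbor $Q$ of $V$ with $\ell(T^nQ)=\ell(V)$ for almost all $n$. By (L2), a side lying between two cut neighbors is cut and has their value. This finishes the proof.
\end{proof}

\begin{prop}\label{prop-one}
A labeling takes the same value on all cut sides.
\end{prop}

\begin{proof}
Let $d_0$ be a boundary component of $V(0,4)$. By Humphries' theorem \cite[Section 4.4]{fm}, the twists about $d_0$ and the curves $c_j$ generate $\G$. We first check that each of these curves either misses $\partial v_a$, or meets it in two points with both arcs non-separating.

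For $v_a=V(i,j)$, the only curves $c_l$ meeting $\partial v_a$ are $c_i$ and $c_j$. Each of their arcs is crossed once by an adjacent curve $c_{l\pm 1}$ contained in the same side. The curve $d_0$ maps homeomorphically onto a circle around $p_1,\ldots,p_4$. Since $v_a$ and $v_a^c$ each contain at least three branch points, this circle meets the circle under $\partial v_a$ in at most two points. If they cross, each of $v_a$, $v_a^c$ contains one of $c_0$, $c_4$, and these cross $d_0$ once. So the conclusion of Lemma \ref{lem-line} holds for each generator and each cut $v_a$.

We claim that a labeling $\ell$ is constant on the cut terms of the cycle. Suppose that $v_a$ is cut and $v_{a+1}$ is not. Some $T=T_{c_j}$ fixes $v_a$ and moves $v_{a+1}$. For almost all $n$, the labeling $\ell \circ T^n$ agrees with $\ell$ on all terms that are cut for $\ell$, and by (L3) it makes $v_{a+1}$ cut. Repeating this, we reach a labeling for which all terms are cut, without changing the original cut values. The claim follows from (L2).

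By the claim and (L5), the cut sides among the $\gamma v_a$ have a well-defined common value $\lambda(\gamma)$ for each $\gamma \in \G$. If $T$ is a generator, Lemma \ref{lem-line} applied to $\ell \circ \gamma$ and to $\ell \circ \gamma T$ gives
\[\lambda(\gamma)=\lambda(\gamma T^n)=\lambda(\gamma T)\]
for almost all $n$. So $\lambda$ is constant. Every low member of $P$ is a translate of $v_1$, so $\ell$ is constant on the cut low sides. Finally, a cut balanced side has a cut lower neighbor by (L3), and high sides are handled by (L1).
\end{proof}

Call a domain {\it admissible} if it is not an annulus with non-separating core. If $\Aut(P)$ preserves the set of toral intervals, call every domain admissible. Lemma \ref{lem-toral} will show that the latter is always the case.

\begin{lem}\label{lem-bound}
For each finite set $F\subset P$, the diameter of $\bigcup_{V\in F}\pi_Y(\partial \phi V)$ is bounded independently of $\phi \in \Aut(P)$ and of the admissible domain $Y$. Moreover, for all such $\phi$ and $Y$, some $\pi_Y(\partial \phi v_a)$ is non-empty.
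\end{lem}

\begin{proof}
Given $\phi$ and $Y$, declare $V$ cut if $\pi_Y(\partial \phi V)\neq \emptyset$, and give all cut sides one common value. If $V$ is uncut, give it value $1$ when $Y$ is an annulus about a component of $\partial \phi V$. Otherwise give it value $2$ or $0$, according as $Y$ lies in $\phi V$ or in $\phi V^c$. We check that this is a labeling.

Conditions (L1) and (L2) hold because neighbors differ by a pair of pants. A side $V$ is uncut exactly when $\phi V$ is fixed by a given pseudo-Anosov map of $Y$, or by the twist if $Y$ is an annulus. So (L3) follows from Lemma \ref{lem-side} (iii).

In (L4), $Y$ is an annulus whose core $c$ lies in $\partial \phi W$ but not in $\partial \phi R$, and we must show that $c$ is not in $\partial \phi Q$. This is clear if $c$ is separating, for then $c=\partial \phi W$. Otherwise $(\phi R,\phi Q)$ is toral by admissibility, and $c$ is non-peripheral in its torus.

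For (L5) we may absorb $\gamma$ into $\phi$. Suppose that no $v_a$ is cut. Two consecutive terms cannot both have value $1$. This is clear unless $Y$ is an annulus with non-separating core. In that case $\phi$ preserves toral intervals, hence the genus of balanced sides, so one of $\phi v_a$, $\phi v_{a+1}$ is bounded by a single separating curve and cannot give the value $1$.

By (L2), $\ell(v_{2i})=2$ therefore implies $\ell(v_{2i+2})=2$. As $v_{2i+2m}=v_{2i}^c$, no balanced term has value $2$ or $0$. So $Y$ is an annulus whose core $c$ lies in every $\partial \phi v_{2i}$. Then $c$ is non-separating, and $g$ must be odd. Inside $H_1(M)$ we have
\[H_1(\phi v_{2i})=H_1(\phi v_{2i+1})+\Z[c]=H_1(\phi v_{2i+2}).\]
Hence $\phi v_0$ and its complement carry the same subgroup of $H_1(M)$. This is impossible, since they are disjoint and have positive genus. This proves (L5), and with it the last assertion of the lemma.

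Now suppose that the diameters tend to infinity along a sequence $(\phi_k,Y_k)$. Fix a non-principal ultrafilter. Declare $V$ cut, or give it the value $0$, $1$ or $2$, according to its status for ultrafilter-most $k$. On the cut sides, the condition
\[\lim_k d_{Y_k}(\partial \phi_kV,\partial \phi_kV')<\infty\]
is an equivalence relation, where the limit is along the ultrafilter. Let the value of a cut side be its class. Cut neighbors are equivalent because their boundaries are disjoint, and so are $V$ and $V^c$. Every other instance of (L1)--(L5) involves only finitely many sides, so it passes to the limit. We obtain a labeling with two different values on cut members of $F$, which contradicts Proposition \ref{prop-one}.
\end{proof}

\begin{lem}\label{lem-toral}
$\Aut(P)$ preserves the set of toral intervals.
\end{lem}

\begin{proof}
Suppose that $\phi$ maps an interval $I$ with two-holed torus $B$ onto an interval $I'$ with four-holed sphere $B'$. Each $W'\in I'$ has exactly one boundary component $\theta(W')$ which is non-peripheral in $B'$, and $\theta$ maps $I'$ onto the vertex set of the Farey graph $C(B')$. Choose a one-holed torus $E\subset B$, and put $s=\partial E$. The boundary of any member of $I$ contains a pants decomposition of $B$ by non-separating curves. It therefore projects to $E$ and to the annulus about $s$. These two domains are admissible, and so is $B'$.

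Fix $W\in I$ and a pseudo-Anosov map $f$ supported on $E$. Define
\[q\colon \Z^2\to C(B'),\qquad q(k,n)=\theta(\phi(f^kT_s^nW)).\]
Lemma \ref{lem-bound}, applied to $\{W,fW,T_sW\}$ and the automorphisms $\phi f^kT_s^n$, shows that $q$ is Lipschitz.

The pairs in $I'$ whose images under $\theta$ are equal or adjacent fall into finitely many $\G$-orbits. By Lemma \ref{lem-bound} again, $d_E$ and $d_s$ are bounded on their images under $\phi^{-1}$. Thus the distance from $q(k,n)$ to $q(k',n')$ linearly bounds the sum of $d_E$ and $d_s$ between the boundaries of $f^kT_s^nW$ and $f^{k'}T_s^{n'}W$. Now $f$ is loxodromic on $C(E)$, while $T_s$ acts trivially there and is loxodromic on the annular complex of $s$. So this sum grows at least linearly in $|k-k'|+|n-n'|$. Hence $q$ is a quasi-isometric embedding of $\Z^2$ into a hyperbolic graph, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-poset} in the remaining case]
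As in \cite{rs}, we turn bounds on projections into a quasi-isometry of $\Gd$. All domains are admissible by Lemma \ref{lem-toral}. By Lemma \ref{lem-bound} and Theorem \ref{thm-known} (iii), for each finite $F\subset P$ the boundary curves of $(\phi V)_{V\in F}$ have intersection numbers bounded independently of $\phi$. These tuples therefore fall into finitely many $\Gd$-orbits.

Let $\mathbf{v}$ be the tuple $(v_a)$. Choose a finite set $\Psi \subset \Aut(P)$ which contains the images of generators of $\Gd$, and such that $\Psi \mathbf{v}$ meets every $\Gd$-orbit in $\Aut(P)\mathbf{v}$. Form the graph with vertices $\phi \mathbf{v}$ and edges $\{\phi \mathbf{v},\phi \psi \mathbf{v}\}$, where $\phi \in \Aut(P)$ and $\psi \in \Psi$. It is connected, $\Aut(P)$ acts on it, and $\Gd$ has finitely many orbits of vertices and of edges. The vertex stabilizers in $\Gd$ are finite, because the boundary curves of $\phi \mathbf{v}$ fill $M$ by the last assertion of Lemma \ref{lem-bound}. So the graph is equivariantly quasi-isometric to $\Gd$, and Theorem \ref{thm-known} (ii) defines $r$. It is Borel as before.
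\end{proof}

\section{Self ME couplings}\label{sec-me}

A {\it ME coupling} of $\Gamma$ and $\Lambda$ is a non-null standard $\sigma$-finite measure space with a measure-preserving $(\Gamma \times \Lambda)$-action in which each factor acts freely with a fundamental domain of finite measure. Given homomorphisms $\pi$, $\rho$ from $\Gamma$, $\Lambda$ to a discrete group, a Borel map $\Phi$ from the coupling to that group is called {\it equivariant} if
\[\Phi((\gamma,\lambda)\omega)=\pi(\gamma)\Phi(\omega)\rho(\lambda)^{-1}\]
almost everywhere. For subgroups, $\pi$ and $\rho$ are understood to be the inclusions.

We call a subgroup of $\G$ {\it pure} if it acts trivially on $H_1(M;\Z/3)$. Such a group is torsion-free. An element of it which preserves a finite set of curves fixes each of them. The stabilizer of a multicurve preserves each complementary component $U$ and has torsion-free image in $\Gamma(U)$. See \cite{ivanov} for these facts. In this section we prove the following

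\begin{thm}\label{thm-self}
Let $M$ be closed and of genus $g\geq 3$, and let $N$ be a pure normal subgroup of $\G$ containing a small element. Then every ME coupling of $N$ with itself has an equivariant map to $\Gd$.
\end{thm}

\subsection{Local notions}

Let $G$ be a finite direct product of pure groups, and let $\Omega$ be a ME coupling of $G$ with itself. For $K\leq G$ put $K^1=K\times G$ and $K^2=G\times K$. For $D\leq G\times G$ and a Borel set $A\subset \Omega$, let $D|_A$ be the groupoid of pairs $(d,x)$ with $d\in D$ and $x,dx\in A$.

We say that a property holds {\it at $\omega$} if $\omega$ lies in the essential union of the sets $A$ on which it holds. Only countably many subgroups will occur, and all statements are meant for almost every $\omega$. We write $D\lw D'$ for the property that $d\in D'$ for all $(d,x)\in D|_A$, and $D\ew D'$ if also $D'\lw D$. We call $D$ {\it amenable} at $\omega$ for the property that $D|_A$ is amenable. The relation $\lw$ is transitive and compatible with finite intersections. The existence of fundamental domains gives $\{e\}^1\ew \{e\}^2$.

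Let $E\leq G\times G$, and let $\rho \colon E\to \Gamma(U)$ be the projection to one of the pure factors, followed by restriction to an invariant non-annular domain $U$. For $D\leq E$ we use the following terms at $\omega$.
\begin{itemize}
\item $D$ is {\it trivial} on $U$ if $D\lw \ker \rho$.
\item $D$ {\it fixes} a curve $c$ of $C(U)$ if $D\lw \rho^{-1}({\rm Stab}(c))$.
\item $D$ is {\it elementary} on $U$ if there is a $D|_A$-equivariant Borel map from $A$ to the non-empty finite subsets of $C(U)^{(0)}\sqcup \partial C(U)$.
\end{itemize}
These properties, and amenability, pass from $D$ to any $D'\lw D$. A $D|_A$-equivariant map extends uniquely to a $D$-equivariant map on $DA$.

\begin{lem}\label{lem-basic}
Let $K,K'\leq G$ and $i\in \{1,2\}$.
\begin{enumerate}
\item[(i)] If $K^i\lw K'^i$, then $K\cap K'$ has finite index in $K$.
\item[(ii)] $K^i$ is amenable at $\omega$ if and only if $K$ is amenable.
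\item[(iii)] If $\rho \colon K^i\to \Gamma(U)$ factors through $K$ and its image contains two independent pseudo-Anosov elements, then $K^i$ is not elementary on $U$ at $\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
The quotient of $\Omega$ by the other copy of $G$ has a finite $K$-invariant measure. This gives (ii). It also shows that a $K^i|_A$-equivariant map to a $K$-space produces a non-zero finite $K$-invariant measure on that space. For (i), apply this to the constant map to the trivial coset in $K/(K\cap K')$. For (iii), such a measure is excluded by north-south dynamics.
\end{proof}

The next lemma restates arguments from \cite[Chapter 4]{kida}. We include the proof because $\rho$ may have a kernel. It uses three facts from \cite{kida}.
\begin{enumerate}
\item[(F1)] There is an equivariant Borel map sending each point of $\mathcal{PMF}(U)$ either to a point of $\partial C(U)$ or to a non-empty multicurve.
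\item[(F2)] There is an equivariant Borel map sending each triple of distinct points of $\partial C(U)$ to a non-empty finite set of curves.
\item[(F3)] The action of $\Gamma(U)$ on the subsets of $\partial C(U)$ with one or two elements is amenable for every quasi-invariant measure.
\end{enumerate}

\begin{lem}\label{lem-elem}
The following hold at $\omega$.
\begin{enumerate}
\item[(i)] If $D$ is amenable, then it is elementary on $U$.
\item[(ii)] If $D$ is normal in $D'\leq E$ and is elementary and non-trivial on $U$, then $D'$ is elementary on $U$.
\item[(iii)] Suppose that $E\leq L^2$ and that $\rho$ factors through a homomorphism $L\to \Gamma(U)$ with amenable kernel. If $D$ is elementary on $U$ and fixes no curve of $U$, then $D$ is amenable.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Amenability gives an equivariant map to the probability measures on $\mathcal{PMF}(U)$, and hence by (F1) to those on $C(U)^{(0)}\sqcup \partial C(U)$. If the measure charges the curves, take the curves of largest mass. If it is carried by at most two points of $\partial C(U)$, take its atoms. Otherwise apply (F2) to its third power, which leads back to the first case.

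(ii) Where $D$ fixes some curve, consider the subsurface filled by all the curves fixed at $\omega$, with annular components allowed. Finitely many of these curves fill it. It is not $U$, because $D$ is non-trivial and $\rho$ has torsion-free image. Its non-peripheral boundary curves give a $D'$-equivariant map.

Where $D$ fixes no curve, purity and (F2) force every $D$-equivariant finite set to consist of at most two points of $\partial C(U)$. The union of two equivariant maps is equivariant, so there is an essentially unique largest one. By normality, it is $D'$-equivariant.

(iii) As just seen, the equivariant map takes values in the space of (F3). The group $L$ acts amenably on this space, because the kernel is amenable. If $A$ lies in a fundamental domain for $G\times \{e\}$, then the second coordinate is a cocycle $D|_A\to L$ with trivial kernel. A groupoid with such a cocycle and an equivariant map to an amenable $L$-space is amenable; see \cite[Proposition 4.33]{kida}.
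\end{proof}

\subsection{Recovering the sides}

Let $N$ be as in Theorem \ref{thm-self}, and take $G=N$. For a connected subsurface $U$, let $N_U$ be the group of elements of $N$ supported in $U$. Call $U$ {\it active} if some $f\in N$ preserves $U$ and moves a curve $d$ in $U$.

Suppose that $U$ is active. As in \cite{bm}, the commutator $[f,T_d]=T_{fd}T_d^{-1}$ lies in $N_U$. The image of $N_U$ in $\Gamma(U)$ is thus infinite and normalized by a finite index subgroup, so it contains independent pseudo-Anosov elements \cite{ivanov}. In particular $N_U$ is non-amenable. If $U$ is not active, then $N_U$ consists of multitwists along $\partial U$.

Let $\mathcal{P}$ be the set of sides $V$ such that $V$ and $V^c$ are both active.

\begin{prop}\label{prop-sides}
For almost every $\omega$ there is a unique poset automorphism $\phi_{\omega}$ of $\mathcal{P}$, commuting with complements, such that $N_V^1\ew N_{\phi_{\omega}V}^2$ for all $V\in \mathcal{P}$.
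\end{prop}

\begin{proof}
Fix $V\in \mathcal{P}$ and an element $a\in N_V$ which is pseudo-Anosov on $V$. Let $S_V$ be the stabilizer of $\partial V$ in $N$. Consider a multicurve $\mu$, possibly empty, whose stabilizer $L$ in $N$ satisfies $S_V^1\lw L^2$. Let $\Theta \leq L$ be the subgroup of multitwists along $\mu$, and put $E=S_V\times L$, so that $E\ew S_V^1$. We claim that
\begin{equation}\label{eq-twist}
\langle a\rangle^1\not\lw \Theta^2.
\end{equation}
Otherwise $\langle a\rangle^1\lw S_V\times \Theta$. By Lemma \ref{lem-basic} (i), the group $S_V\times \Theta$ is then non-trivial on $V$, through the first coordinate. It is amenable at $\omega$ and normal in $E$. By Lemma \ref{lem-elem}, $E$ is elementary on $V$, contrary to Lemma \ref{lem-basic} (iii). This proves the claim.

Now let $U$ be a complementary component of $\mu$ other than a pair of pants, on which $E$ acts through the second coordinate. The group $\langle a\rangle \times L$ is amenable at $\omega$ and normal in $\langle a\rangle N_{V^c}\times L$, and $N_{V^c}\times L$ is normal in $E$. Two applications of Lemma \ref{lem-elem} give:
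\begin{itemize}
\item[($*$)] if $\langle a\rangle \times L$ and $N_{V^c}\times L$ are both non-trivial on $U$ at $\omega$, then $E$ is elementary on $U$ at $\omega$.
\end{itemize}

{\it Step 1.} Choose $\mu$ maximal with $S_V^1\lw L^2$. Then $E$ fixes no curve in any complementary component of $\mu$ at $\omega$. So each component is a pair of pants or is active. They are not all pairs of pants, since then $L=\Theta$ and $S_V$ would be amenable.

Suppose that exactly one component $U$ is active. The kernel of $L\to \Gamma(U)$ is then $\Theta$. By (\ref{eq-twist}) and the non-amenability of $N_{V^c}$, the hypothesis of ($*$) holds. Lemma \ref{lem-elem} (iii) shows that $E$ is amenable at $\omega$, a contradiction.

So there are two active components $U$, $U'$. The component $V'$ of $U^c$ containing $U'$ belongs to $\mathcal{P}$, and $S_V^1\lw S_{V'}^2$. Exchanging the coordinates, we find $V''\in \mathcal{P}$ with $S_{V'}^2\lw S_{V''}^1$. By Lemma \ref{lem-basic} (i), a finite index subgroup of $S_V$ fixes $\partial V''$. Hence $\partial V''\subset \partial V$, and the two are equal by minimality. Therefore $S_V^1\ew S_{V'}^2$.

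{\it Step 2.} Take now $\mu=\partial V'$. Then $E\ew S_{V'}^2$ is elementary on neither $V'$ nor $V'^c$. By (\ref{eq-twist}), $\langle a\rangle \times L$ is non-trivial on one of these two sides, say $U$. By ($*$), $N_{V^c}\times L$ is trivial on $U$. Exchanging $V$ and $V^c$, we see that $N_V\times L$ is also trivial on one of the two sides, which must be $U^c$. Thus
\[N_V^1\lw N_U^2,\qquad N_{V^c}^1\lw N_{U^c}^2.\]

For $V_1,V_2\in \mathcal{P}$, a finite index subgroup of $N_{V_1}$ lies in $N_{V_2}$ if and only if $V_1\subset V_2$. Apply the same argument to $U$ with the coordinates exchanged. By Lemma \ref{lem-basic} (i), the resulting side contains $V$ and its complement contains $V^c$, so it is $V$. Hence both displayed relations are equivalences. The same criterion shows that $U$ is unique and that $V\mapsto U$ is an automorphism of $\mathcal{P}$.
\end{proof}

If $\mathcal{P}$ contains only balanced sides, we need one more lemma.

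\begin{lem}\label{lem-small}
Suppose that no side $V$ with $|V|<g-1$ is active. Then each small element $f\in N$ is a multitwist whose twisting curves are exactly the boundary components of a low side.
\end{lem}

\begin{proof}
The complement of the pseudo-Anosov components and twisting annuli of $f$ has a component $C$ with $|C|\geq g$. The components $U_1,\ldots,U_k$ of $C^c$ are annuli or sides, and $\sum |U_i|\leq g-2$. None of them is active. So $f$ is a multitwist, and its twisting curves are the components of $\partial C$.

If some $U_i$ were an annulus, it would lie, together with an arc of $C$, in an active one-holed torus. This is excluded, so all $U_i$ are sides. Let $x$ and $x_i$ be the genera of $C$ and $U_i$, and let $n$ be the number of components of $\partial C$. Then
\[2x+n-2=|C|\geq g=x+\sum x_i+n-k,\]
so $x\geq 2+\sum (x_i-1)$. Thus $C$ has positive genus, or some $U_j$ with $j\neq 1$ is planar and so has several boundary components. In either case $C$ contains an arc $\beta$ with ends on $\partial U_1$ which is non-separating in $U_1^c$.

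The side $U_1+\beta$ is preserved by $f$ and contains a twisting curve non-peripherally, so it is active. Hence $|U_1|=g-2$ and $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-self}]
We produce from $\phi_{\omega}$ an automorphism of some $P_H$. Note that $\mathcal{P}$ is $\G$-invariant and contains every side lying between two of its members. Note also that if $|V|\leq g-1$, then $V$ is contained in a translate of $V^c$. Such a side $V$ therefore belongs to $\mathcal{P}$ as soon as it is active.

Suppose first that some side $V$ with $|V|<g-1$ is active. By Lemma \ref{lem-side} (ii), $|V|$ increases by $1$ along each covering relation of $\mathcal{P}$. So $|\phi_{\omega}V|-|V|$ is constant on each connected component of the poset. By the preceding remark, the least and greatest values of $|V|$ on each component add up to $2g-2$. The constant is therefore zero. Let $H$ be the set of genera of active low sides, which is non-empty. Then $P_H\subset \mathcal{P}$, and $\phi_{\omega}$ restricts to an element of $\Aut(P_H)$.

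Suppose next that there is no such side. Let $H$ be the set of genera of low sides $R$ with $N_R\neq \{e\}$. By Lemma \ref{lem-small}, $H$ is non-empty, and every non-trivial element of such an $N_R$ twists along all of $\partial R$. It follows that the balanced members of $P_H$ lie in $\mathcal{P}$. It also follows that a balanced side $W$ supports a non-trivial element of $N_R$ if and only if $R\subset W$. Indeed, $W^c$ must then lie in $R$ or in $R^c$, and it is too large for $R$.

Let $W,W'\in \mathcal{P}$ with $W'\neq W,W^c$, and let $f$ be a non-trivial element of $N_W\cap N_{W'}$. The sides $W^c$ and $W'^c$ cannot be made disjoint, so they lie in the same component $C$ of the complement of the support of $f$. By Lemma \ref{lem-side} (i), $|C|>g-1$, so $f$ is small. Its low side $R$ lies in both $W$ and $W'$, and is independent of $f$ by Lemma \ref{lem-side} (iii). Thus $N_W\cap N_{W'}=N_R$.

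Conversely, every low $R\in P_H$ arises in this way from any two of its upper neighbors $W$, $W'$. Then
\[N_R^1\ew (N_{\phi_{\omega}W}\cap N_{\phi_{\omega}W'})^2.\]
The intersection is non-trivial by Lemma \ref{lem-basic} (i), so it equals $N_{R'}$ for a low $R'\in P_H$. The same lemma shows that $R'$ is determined by the relation $N_R^1\ew N_{R'}^2$, and that $R\mapsto R'$ respects inclusion in balanced sides. By symmetry it is a bijection. Setting $\phi_{\omega}R=R'$ and $\phi_{\omega}R^c=R'^c$, we again obtain an element of $\Aut(P_H)$.

In both cases $\omega \mapsto \phi_{\omega}$ is Borel, and uniqueness gives $\phi_{(\gamma,\gamma')\omega}=\gamma'\phi_{\omega}\gamma^{-1}$. With $r$ as in Theorem \ref{thm-poset}, the map $\Phi(\omega)=r(\phi_{\omega})^{-1}$ is equivariant.
\end{proof}

\section{Orbit equivalence rigidity}\label{sec-oe}

We say that $G$ is {\it rigid in} a discrete group $\widehat{G}\geq G$ if every ME coupling of $G$ with itself has an equivariant map to $\widehat{G}$, and every finite index subgroup of $G$ has trivial centralizer in $\widehat{G}$. This is a case of Kida's coupling rigidity. The following principle goes back to Furman \cite{furman1} and Monod and Shalom \cite{ms}.

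\begin{thm}[{\cite[Theorem 3.5]{kida-am}}]\label{thm-rep}
If $G$ is rigid in $\widehat{G}$ and $\Sigma$ is a ME coupling of $G$ and a discrete group $\Lambda$, then there are a homomorphism $\rho \colon \Lambda \to \widehat{G}$ with finite kernel and an equivariant map $\Sigma \to \widehat{G}$.
\end{thm}

We record its standard consequences.

\begin{lem}\label{lem-rigid}
Let $G$ be rigid in $\widehat{G}$, and let $G_0\leq G$ have finite index.
\begin{enumerate}
\item[(i)] Given $\rho \colon \Lambda \to \widehat{G}$, a ME coupling of $G_0$ and $\Lambda$ has at most one equivariant map to $\widehat{G}$.
\item[(ii)] $G_0$ is rigid in $\widehat{G}$.
\item[(iii)] Each isomorphism between finite index subgroups of $G$ is conjugation by a unique element of $\widehat{G}$.
\item[(iv)] Let $\Gamma$ contain $G$ with finite index, and let $\Sigma$ be a ME coupling of $\Gamma$ and $\Lambda$. Then there are homomorphisms $\pi$, $\rho$ from $\Gamma$, $\Lambda$ to $\widehat{G}$ with finite kernels and commensurable images, and an equivariant map $\Phi \colon \Sigma \to \widehat{G}$ with $\Phi^{-1}(e)$ non-null.
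\end{enumerate}
\end{lem}

\begin{proof}
For two equivariant maps $\Phi$, $\Phi'$, the map $\omega \mapsto \Phi'(\omega)\Phi(\omega)^{-1}$ is $\Lambda$-invariant. It yields a finite measure on $\widehat{G}$ which is invariant under conjugation by $G_0$, and so is concentrated at $e$. This proves (i). For (ii), induce a coupling from $G_0\times G_0$ to $G\times G$. For (iii), use as a coupling the quotient of $G\times G$ by the graph of the isomorphism.

In (iv), assertion (iii) applied to conjugation by elements of $\Gamma$ defines $\pi$. It is the identity on $G$, so its kernel is finite. Theorem \ref{thm-rep} gives $\rho$ and a $(G\times \Lambda)$-equivariant map $\Phi$. For $\gamma \in \Gamma$, the map $\omega \mapsto \pi(\gamma)^{-1}\Phi(\gamma \omega)$ is equivariant for $(G\cap \gamma^{-1}G\gamma)\times \Lambda$, so it equals $\Phi$ by (i). After conjugating $\rho$ and translating $\Phi$, we may assume that $\Phi^{-1}(e)$ is non-null. The finite invariant measures on $\Sigma/\Lambda$ and $\Sigma/\Gamma$ then show that $\pi(\Gamma)\cap \rho(\Lambda)$ has finite index in both images.
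\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
A small element has infinite order, and its non-zero powers are small. So a factor of type (a) has a finite index subgroup to which Theorem \ref{thm-self} applies. The fixed points of the pseudo-Anosov elements of this normal subgroup are dense in $\mathcal{PMF}(M_i)$, so its finite index subgroups have trivial centralizer. Hence it is rigid in $\Gamma(M_i)^{\diamond}$.

For a factor of type (b), commensurability allows us to replace the two-holed torus and the closed surface of genus $2$ by the five-holed and six-holed spheres. Finite index subgroups of $\Gamma(M_i)$ are then rigid in $\Gamma(M_i)^{\diamond}$ by \cite{kida-mer}.

By Lemma \ref{lem-rigid} (ii), $\Gamma$ has a finite index subgroup $G=G_1\times \cdots \times G_n$, where each $G_i$ is pure, of finite index in $N_i$, and rigid in some $\widehat{G}_i$. By Lemma \ref{lem-rigid} (iv), two of these torsion-free factors which are measure equivalent have isomorphic finite index subgroups. After shrinking the factors, we may therefore identify all those in one measure equivalence class with a single group, and use a single overgroup for them. Let $\mathfrak{S}$ be the group of permutations of the factors preserving these classes, and put
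\[\widehat{G}=(\widehat{G}_1\times \cdots \times \widehat{G}_n)\rtimes \mathfrak{S}.\]
We show that $G$ is rigid in $\widehat{G}$. The condition on centralizers is clear. Let $\Omega$ be a ME coupling of $G$ with itself. As in \cite{ms} and \cite{kida-mer}, we first match the factors.

Let $G\times G$ act on each $M_j$ through the second coordinate. It is elementary on none of them. Choose $a_i\in G_i\setminus \{e\}$. The group $\langle a_i\rangle^1$ is amenable at $\omega$, and by Lemma \ref{lem-basic} (i) it is non-trivial on some $M_{t(i)}$. For $l\neq i$, it is normal in $(\langle a_i\rangle G_l)^1$, so $G_l^1$ is elementary on $M_{t(i)}$ by Lemma \ref{lem-elem}. Being normal in $G\times G$, the group $G_l^1$ must then be trivial on $M_{t(i)}$. Hence $t$ is a permutation and $G_i^1\lw G_{t(i)}^2$ for all $i$. By symmetry and Lemma \ref{lem-basic} (i),
\[G_i^1\ew G_{t(i)}^2.\]
These relations determine $t$, and they hold on a $(G\times G)$-invariant set $\Omega_t$.

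Let $A\subset \Omega_t$ be a non-null set on which the $i$-th relation holds, and put $\Sigma=(G_i\times G_{t(i)})A$. Then $\Sigma/(\{e\}\times G_{t(i)})$ injects into $\Omega/(\{e\}\times G)$, and likewise for the first coordinate. So $\Sigma$ is a ME coupling of $G_i$ and $G_{t(i)}$. In particular $t\in \mathfrak{S}$, and $\Sigma$ has a unique equivariant map to $\widehat{G}_i$.

Countably many such couplings cover $\Omega_t$, and the remaining factors of $G\times G$ permute these couplings. By uniqueness, the maps fit together into a map $\Phi_i\colon \Omega_t\to \widehat{G}_i$ satisfying
\[\Phi_i((x,y)\omega)=x_i\Phi_i(\omega)y_{t(i)}^{-1}\qquad (x,y\in G).\]
Let $s_t\in \mathfrak{S}$ be the element with $s_tys_t^{-1}=(y_{t(i)})_i$. Then $(\Phi_i(\omega))_i\,s_t$ defines an equivariant map on $\Omega_t$. Thus $G$ is rigid in $\widehat{G}$, and Lemma \ref{lem-rigid} (iv) proves the assertion on measure equivalence.

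The rest follows \cite{furman2} and \cite{kida-oe}. Suppose that ergodic standard actions of $\Gamma$ on $X$ and of $\Lambda$ on $Y$ are WOE. By \cite[Theorem 3.3]{furman2}, there is a ME coupling $\Sigma$ with $\Sigma/\Lambda \simeq X$ and $\Sigma/\Gamma \simeq Y$ equivariantly. Take $\pi$, $\rho$, $\Phi$ as in Lemma \ref{lem-rigid} (iv). Put $\Gamma_1=\pi(\Gamma)$, $\Lambda_1=\rho(\Lambda)$ and $\Delta=\Gamma_1\cap \Lambda_1$. Let $Z$ be the quotient of $\Phi^{-1}(e)$ by $\ker \pi \times \ker \rho$, with the diagonal action of $\Delta$.

By ergodicity, $\Phi$ takes values in $\Gamma_1\Lambda_1$. It therefore induces a $\Gamma_1$-equivariant map $X/\ker \pi \to \Gamma_1/\Delta$, whose fiber over the trivial coset is $Z$. So the action of $\Gamma_1$ on $X/\ker \pi$ is induced from that of $\Delta$ on $Z$. In the same way, so is the action of $\Lambda_1$ on $Y/\ker \rho$. The two actions are virtually conjugate.
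\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
Let $W$ be a balanced side. Some mapping class exchanges $W$ and $W^c$. By Lemma \ref{lem-side} (i), the boundary of any balanced side other than these two meets both of them essentially. So the disconnected subsurface $W\sqcup W^c$ is $\G$-overlapping in the sense of \cite{cmm}. Let $f$ be a partial pseudo-Anosov element with support $W$. Theorem 1.1 of \cite{cmm} states in this situation that the normal closure $N$ of a suitable power of $f$ is a free product of copies of $F_{\infty}\times F_{\infty}$. This power is the identity on $W^c$, and $|W^c|=g-1$.

Let $\Lambda$ be obtained from this free product by replacing one factor $F_{\infty}=\Z \ast F_{\infty}$ with $\Z^{3g}\ast F_{\infty}$. The groups $\Z$ and $\Z^{3g}$ have orbit equivalent standard actions \cite{ow}, and this property is stable under direct and free products \cite{gab}. Passing to an ergodic component, we obtain orbit equivalent ergodic standard actions of $N$ and $\Lambda$. They are not virtually conjugate, since both groups are torsion-free and abelian subgroups of $\G$ have rank at most $3g-3$.
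\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ex}]
For (i), take a side $V$ which is a two-holed torus. Then $|V^c|=2g-4\geq g$. The twists about two distinct curves in $V$ bounding one-holed tori generate a non-abelian free subgroup of the Torelli group. Each group in (i) contains a term of the derived series of this free group, and hence a small element.

For (ii), the complement of a non-separating curve has $|C|=2g-2$. A curve bounding genus $k<g/2$ has a complementary component with $|C|=2(g-k)-1\geq g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-comm}]
A finite index subgroup of $N$ is rigid in $\Gd$, so $\Gd \to {\rm Comm}(N)$ is an isomorphism by Lemma \ref{lem-rigid} (iii). The map $\Aut(N)\to {\rm Comm}(N)$ is injective because finite index subgroups of $N$ have trivial centralizer. If $g\geq 2\hat{g}(N)+1$, then some non-trivial element of $N$ is the identity on a connected subsurface $C$ with $|C|=2(g-\hat{g}(N))-1\geq g$.
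\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-vn}]
Theorem E of \cite{chifan} concerns subgroups of $\G$ which act non-elementarily on $C(M)$ and contain two commuting non-amenable subgroups. It states that the crossed product of any ergodic standard action of such a group has a unique group measure space Cartan subalgebra up to unitary conjugacy. It applies to $N$, since the proof of Theorem \ref{thm-self} shows that $\mathcal{P}$ is non-empty. By Singer's theorem \cite{singer}, the two actions are orbit equivalent, and Theorem \ref{thm-main} applies.
\end{proof}

\end{document}
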